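\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}\newcommand{\F}{\mathcal F}\newcommand{\ii}{\mathrm i}
\newcommand{\m}{\mathfrak m}\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Cantor spectrum at typical frequencies]{Cantor spectrum for the multidimensional critical almost Mathieu operator at typical frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the two-dimensional critical almost Mathieu operator has Cantor spectrum of zero measure unless both frequencies are Liouville numbers. In every dimension this holds for a residual set of frequencies, whereas in high dimensions the spectrum contains an interval for almost every frequency. We also show that the spectrum of the one-dimensional critical operator has Hausdorff dimension at most an absolute constant $s_*<1/2$ at every irrational frequency, and Hausdorff dimension zero at every Liouville frequency.
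\end{abstract}

\maketitle

\section{Introduction}

We study the critical almost Mathieu operator (AMO) on $\ell^2(\Z^d)$,
$$
(M_{\vec\alpha}u)(\bm n)=\sum_{|\bm m-\bm n|=1}u(\bm m)+2\sum_{j=1}^d\cos2\pi(\theta_j+n_j\alpha_j)\,u(\bm n),
$$
with irrational $\alpha_j$. Let $\Sigma_\alpha$ be its spectrum when $d=1$. The variables separate, so
$$
\Sp(M_{\vec\alpha})=\Sigma_{\alpha_1}+\dots+\Sigma_{\alpha_d}.
$$
This is a perfect compact set. We ask for which frequencies it is a Cantor set.

\subsection{Cantor spectrum for multidimensional Schr\"odinger operators}

Sums of Cantor sets tend to fill intervals, and this happens for the separable AMO at small coupling and Diophantine frequencies \cite{Ta}. Bourgain \cite{Bo} found spectral gaps for a set of frequencies of positive measure. Damanik, Fillman and Gorodetski \cite{DFG} constructed limit-periodic operators with zero-measure Cantor spectrum in any dimension, and asked for quasi-periodic examples. Helffer, Liu, Qu and Zhou \cite{HLQZ} showed that $M_{\vec\alpha}$ is one, for a dense set of $\vec\alpha$ of positive Hausdorff dimension. Their frequencies have partial quotients which are bounded and eventually all large, so they form a meagre null set. For monotone potentials, see \cite{KPS}.

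Our main result settles the typical case in two dimensions.

\begin{thm}\label{main}
Let $d=2$, and let $\alpha_1,\alpha_2$ be irrational and not both Liouville. Then $\Sp(M_{\vec\alpha})$ is a Cantor set of Hausdorff dimension less than one. In particular, it is a Cantor set of zero measure for almost every $\vec\alpha\in\T^2$.
\end{thm}

For $\alpha=[a_1,a_2,\dots]$ with convergents $p_n/q_n$, put
$$
\underline\kappa(\alpha)=\liminf\frac{\log q_n}n,\qquad
\overline\kappa(\alpha)=\limsup\frac{\log q_n}n,\qquad
\nu(\alpha)=\limsup\frac{\log q_{n+1}}{\log q_n}.
$$
The Liouville numbers are those with $\nu=\infty$, and $\nu=1$ almost everywhere.

\begin{thm}\label{main-2}
There are absolute constants $s_*<1/2$ and $C_*$ such that the following hold with
$$
\Psi(\kappa)=\min\Big\{s_*,\ C_*\frac{\log(2+\kappa)}{\kappa}\Big\},\qquad\Psi(\infty)=0 .
$$

(1) If $\sum_{j=1}^d\Psi(\underline\kappa(\alpha_j))<1$ and at most one $\alpha_j$ is Liouville, then $\Sp(M_{\vec\alpha})$ is a Cantor set of Hausdorff dimension less than one.

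(2) For every $d$, the set of $\vec\alpha\in\T^d$ with zero-measure Cantor spectrum is residual. For $d\ge3$ it has Hausdorff dimension greater than $1+d/2$ in every nonempty open set.
\end{thm}

The conclusion of Theorem \ref{main} extends neither to all frequencies nor to all dimensions.

\begin{thm}\label{main-3}
(1) For every $d\ge2$, $\Sp(M_{\vec\alpha})$ contains an interval for a dense set of $\vec\alpha$ with $(1,\vec\alpha)$ rationally independent.

(2) There is $d_0$ such that, for $d\ge d_0$, $\Sp(M_{\vec\alpha})$ contains an interval for almost every $\vec\alpha\in\T^d$.
\end{thm}

\begin{rem}
We do not determine the almost sure behaviour for $3\le d<d_0$, and we do not compute $s_*$ or $d_0$.
\end{rem}

\subsection{Fractal dimensions of the spectrum of the critical AMO}

Wilkinson and Austin \cite{WA} found the numerical value $0.498$ for the dimension of $\Sigma_\alpha$ at the golden mean, and conjectured that the dimension is always below $1/2$. For the upper box dimension this fails when $\beta(\alpha)=\limsup q_n^{-1}\log q_{n+1}>0$ \cite{JZ}. For these frequencies $\dim_H\Sigma_\alpha=0$, by a theorem of Avila, Last, Shamis and Zhou \cite{ALSZ} extending \cite{LS}. Becker, Jitomirskaya and Krasovsky proved that $\dim_H\Sigma_\alpha\le1/2$ for all irrational $\alpha$ \cite{BJK1}, and that $\overline\dim_B\Sigma_\alpha\le\nu/(1+\nu)$ \cite{BJK2}. Qu and Wang \cite{QW} obtained a positive lower bound for almost every $\alpha$.

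The exponent $1/2$ gives no information on the measure of a sum of two spectra. We go below it.

\begin{thm}\label{main-4}
For every irrational $\alpha$,
$$
\dim_H\Sigma_\alpha\le\Psi(\overline\kappa(\alpha))\le s_*<\tfrac12,\qquad
\overline\dim_B\Sigma_\alpha\le\Psi(\underline\kappa(\alpha))+\nu(\alpha)-1 .
$$
In particular, $\dim_H\Sigma_\alpha=0$ for every Liouville $\alpha$.
\end{thm}

Thus the Wilkinson--Austin inequality always holds for the Hausdorff dimension. For the box dimensions it holds whenever $\nu(\alpha)=1$, which includes the golden mean.

\subsection{Ideas of the proof}

As in \cite{DFG,HLQZ}, we control the sum through covers of the summands. The semiclassical covers of Helffer and Sj\"ostrand \cite{HS}, used in \cite{HLQZ}, require large partial quotients. We replace them by covers defined through the Lyapunov exponent at complex energies.

\subsubsection{Structure of the spectrum}
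We use the singular Jacobi representation of \cite{BJK1}, where $\Sigma_\alpha$ is covered by $O(q_n)$ intervals of total length $O(1/q_n)$. We prove a local form of that estimate, valid inside every interval of a nested covering. Aubry duality converts decay of the resolvent into analyticity in the phase. The transmission coefficient across a bond is superharmonic in the energy, and this links different scales. At a large partial quotient all but a few subintervals are very short. Results of this kind appear in \cite{HS,LS,ALSZ}; our constants do not depend on the other partial quotients.

\subsubsection{Estimating the dimensions}
Large partial quotients therefore push the exponent below $1/2$. Between them the spectrum is porous, so the density of states at a gap edge exceeds the square root law. A martingale argument turns this into a definite gain. This step is inspired by Tolsa's theorem \cite{To} on harmonic measure for Ahlfors regular subsets of a line of dimension in $[1/2,1)$.

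For Theorem \ref{main-3}(2) we descend the coverings of two spectra at adjustable speeds, so that one of them branches at every scale. A theorem of Basu and Sly \cite{BS} provides the schedule.

\subsection{Outline of the paper}

Section \ref{s2} states the covering theorem and deduces Theorems \ref{main}, \ref{main-2} and \ref{main-4}. Section \ref{s3} introduces the transmission coefficients. Sections \ref{s4}--\ref{s6} prove the three parts of the covering theorem. Section \ref{s7} proves Theorem \ref{main-3}.

Unless stated otherwise, $C$ and $c$ are positive absolute constants, and $\asymp$ means comparability up to such constants. We write $B(E,y)=[E-y,E+y]$ and $\|x\|_\T=\operatorname{dist}(x,\Z)$.

\section{Proofs of Theorems \ref{main}, \ref{main-2} and \ref{main-4}}\label{s2}

\begin{thm}\label{cover}
There are absolute constants $C,M_0$ with the following property. For every irrational $\alpha\in(0,1)$ there are covers $\D_n$, $n\ge0$, of $\Sigma_\alpha$ by disjoint intervals, each cover refining the previous one. The cover $\D_0$ has at most $C$ members, of length at most $C$. For $I\in\D_n$ and $m\ge n$, the family $\D_m(I)=\{I'\in\D_m:I'\subset I\}$ satisfies:

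(1) $\#\D_m(I)\le Cq_m/q_n$ and $\sum_{I'\in\D_m(I)}|I'|\le C|I|q_n/q_m$.

(2) For $t\ge1$, at most $Ct\log(2q_{n+1}/q_n)$ members of $\D_{n+1}(I)$ have length at least $e^{-t}|I|$.

(3) $\sum_{I'\in\D_{n+M_0}(I)}|I'|^{1/2}\le\frac14|I|^{1/2}$.
\end{thm}

Put $Z_s(n,m)=\max_{I\in\D_n}\sum_{I'\in\D_m(I)}(|I'|/|I|)^s$, so that $Z_s(n,m)\le Z_s(n,k)Z_s(k,m)$. Parts (1) and (2) alone give, for $0<s\le1$ and $a=q_{n+1}/q_n$,
\begin{equation}\label{Z}
Z_{1/2}(n,m)\le C,\qquad Z_s(n,n+1)\le Cs^{-1}a^{-s}\log^2(2a).
\end{equation}
The first bound is Cauchy--Schwarz. For the second, integrate the counting function in (2) against $se^{-st}dt$; by (1) it vanishes for $t<\log a-C$.

\begin{lem}\label{sums}
Let $S_n(s)=\sum_{I\in\D_n}|I|^s$. For suitable $s_*<1/2$ and $C_*$, we have $\sum_nS_n(s)<\infty$ if $s>\Psi(\underline\kappa(\alpha))$, and $\liminf S_n(s)=0$ if $s>\Psi(\overline\kappa(\alpha))$.
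\end{lem}

\begin{proof}
We have $Z_{1/4}(n,n+M_0)\le C^{M_0}$ and $Z_{1/2}(n,n+M_0)\le1/4$. H\"older's inequality gives an absolute $s_*<1/2$ with $Z_{s_*}(n,n+M_0)\le1/2$. So $S_n(s)$ decays exponentially for $s\ge s_*$. For $s<s_*$, put $\kappa_n=n^{-1}\log q_n$. By \eqref{Z} and the AM--GM inequality,
$$
S_n(s)\le C\big(Cs^{-1}(1+\kappa_n)^2e^{-s\kappa_n}\big)^n .
$$
If $C_*$ is large, this is at most $C2^{-n}$ whenever $s\kappa_n\ge C_*\log(2+\kappa_n)$.
\end{proof}

\begin{lem}\label{stop}
Fix $s>\Psi(\underline\kappa(\alpha))$, $\nu>\nu(\alpha)$ and $T>1$. As $\rho\to0$, $\Sigma_\alpha$ is covered by $O(\rho^{1-\nu-s})$ intervals of length at most $\rho$, of which $O(\rho^{-s}\log^2\rho)$ are longer than $\rho^T$.
\end{lem}

\begin{proof}
By Lemma \ref{sums} there are $O(\rho^{-s})$ pairs $(n,I)$ with $I\in\D_n$ and $|I|>\rho$. Each has $q_n\le C/\rho$, so $q_{n+1}/q_n=O(\rho^{1-\nu})$. The members of these families $\D_{n+1}(I)$ of length at most $\rho$ cover $\Sigma_\alpha$. Count them by Theorem \ref{cover}(1),(2).
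\end{proof}

\noindent{\bf Proof of Theorem \ref{main-4}.}
The two bounds follow from Lemmas \ref{sums} and \ref{stop}. Since $q_n$ grows at least exponentially, $\nu(\alpha)=\infty$ implies $\overline\kappa(\alpha)=\infty$. \hfill$\Box$

\smallskip
\noindent{\bf Proof of Theorems \ref{main} and \ref{main-2}.}
Theorem \ref{main} is the case $d=2$ of Theorem \ref{main-2}(1), because $2s_*<1$.

(1) Suppose first that no $\alpha_j$ is Liouville. We show by induction on $d$ that the sum has upper box dimension less than one; the empty sum is $\{0\}$. Choose $s_j>\Psi(\underline\kappa(\alpha_j))$ with $s=\sum s_j<1$, and $\nu>\max\nu(\alpha_j)$. By induction, all sums of $d-1$ of the spectra have upper box dimension below some $1-\gamma<1$. Apply Lemma \ref{stop} with $T=(\nu+1)/\gamma$. In a sum $E_1+\dots+E_d$, either every $E_j$ lies in an interval longer than $\rho^T$, or some $E_j$ lies in one of $O(\rho^{-\nu})$ shorter intervals. Hence $\sum\Sigma_{\alpha_j}$ is covered by
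$$
O\big(\rho^{1-T-s}\log^{2d}\rho+\rho^{-\nu-T(1-\gamma)}\big)=O(\rho^{-T+(1-s)/2})
$$
intervals of length $\rho^T$. This completes the induction.

A Liouville summand has Hausdorff dimension zero. It can be added using $\dim_H(A+A')\le\dim_HA+\overline\dim_BA'$ \cite[Chapter 7]{Fa}.

(2) For rational $\alpha$, let $\Sigma_\alpha$ be the union of the spectra over all phases. Then $\alpha\mapsto\Sigma_\alpha$ is continuous in the Hausdorff metric \cite{AMS}. So $|\sum\Sigma_{\alpha_j}|$ is upper semicontinuous, and its zero set is a $G_\delta$. It is dense for $d\le2$ by (1).

For $d\ge3$, choose $A$ with $(d-2)\Psi(\log A)<1-2s_*$. For large $A'$, the numbers whose partial quotients eventually lie in $[A,A']$ have Hausdorff dimension greater than $1/2$ in every interval \cite{Go}. Part (1) applies to $d-2$ such numbers together with any two non-Liouville irrationals. A product of Frostman measures gives dimension greater than $2+(d-2)/2$ in every open set. This measure also vanishes on the rationally dependent vectors. \hfill$\Box$

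\section{Transmission coefficients and their basic properties}\label{s3}

Fix an irrational $\alpha\in(0,1)$ and write $\Sigma=\Sigma_\alpha$. Recall that $1/(2q_{n+1})<|q_n\alpha-p_n|<1/q_{n+1}$. Any $q_n$ consecutive points of an orbit of the rotation by $\alpha$ are $1/(2q_n)$-separated, and they leave no gap of length $2/q_n$.

Let $\omega$ be the density of states measure, and let $L(z)=\int\log|z-x|\,d\omega(x)$ be the Lyapunov exponent. It is positive and harmonic off $\Sigma$, and it vanishes on $\Sigma$ \cite{BJ}. So for $E\in\Sigma$, $L(E+\ii y)$ increases strictly from $0$ to $\infty$ with $y$.

\subsection{The singular Jacobi representation}

Let $b(\theta)=2\sin\pi\theta$ and $b_j=b(\theta+j\alpha)$. Following \cite{BJK1}, define
$$
(J_\theta u)_j=b_ju_{j+1}+b_{j-1}u_{j-1},\qquad G_\theta(z)=(J_\theta-z)^{-1},
$$
also for complex $\theta$. The \emph{bond} $j$ joins the sites $j$ and $j+1$. Let $(Xu)_j=ju_j$.

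\begin{lem}\label{dual}
For real $\theta$, $J_\theta$ has spectrum $\Sigma$ and density of states $\omega$. For real $y$, the operator $J_{\theta+\ii y}-z$ is invertible if and only if $e^{-\pi yX}(J_\theta-z)e^{\pi yX}$ is, and the inverses have the same norm.
\end{lem}

\begin{proof}
Let $(Su)_j=u_{j+1}$, $Y=e^{\ii\pi(\theta+\alpha X)}$, $U_1=-\ii YS$ and $U_2=\ii Y^*S$. Then $U_2U_1=e^{2\pi\ii\alpha}U_1U_2$. So $U_1,U_2$ generate the irrational rotation algebra, which is simple and has a unique trace. Put
$$
h_{s,t}=e^{\ii s}U_1+e^{-\ii s}U_1^*+e^{\ii t}U_2+e^{-\ii t}U_2^* .
$$
Then $J_\theta=h_{0,0}$, and the AMO is the same element in another representation. This gives the first claim. Next, $J_{\theta+w}=h_{\pi w,-\pi w}$ and $e^{\ii\pi wX}J_\theta e^{-\ii\pi wX}=h_{-\pi w,-\pi w}$. The automorphism $U_1\mapsto U_2$, $U_2\mapsto U_1^*$ sends the latter to the former.
\end{proof}

\subsection{Transmission coefficients}

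For $r=\im z>0$ and $N\ge0$, define
$$
\tau_N(\theta,z)=r\,\|P_{\le0}\,G_\theta(z)\,P_{\ge N}\|,
$$
where the $P$'s are coordinate projections. This is $1$-periodic in $\theta$, decreasing in $N$, and at most $1$ for real $\theta$. If $\theta\notin\Z+\alpha\Z$ and $G_\theta(z)$ exists, its kernel is $u_-(\min(j,k))u_+(\max(j,k))$. Here $u_\pm$ solve $J_\theta u=zu$ and are square summable at $\pm\infty$. Writing $\|u\|_W$ for the $\ell^2$ norm on $W$, we get
\begin{equation}\label{rank}
\tau_N(\theta+k\alpha)=r\|u_-\|_{\le k}\|u_+\|_{\ge k+N}.
\end{equation}
Let $\Theta=\R\setminus(\Z+\alpha\Z)$. For $\theta\in\Theta$ put $\varphi(\theta)=\log(\|u_+\|_{\ge0}/\|u_+\|_{\ge1})\ge0$. Then
\begin{equation}\label{birk}
\log\tau_N(\theta)=\log\tau_0(\theta)-\sum_{k=0}^{N-1}\varphi(\theta+k\alpha).
\end{equation}
Define the correlation length
$$
\ell(z)=\sup_{N\ge1,\ \theta\in\Theta}\frac N{1-\log\tau_N(\theta,z)} .
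$$

\begin{lem}\label{harn}
Let $\theta\in\Theta$, and let gradients be taken in $z$.

(1) $\tau_1(\theta,\cdot)$ is superharmonic in the upper half-plane, and $|\nabla\log\tau_1|\le1/r$.

(2) $|\nabla\log(1-\log\tau_N)|\le2/r$ for $N\ge1$. Hence $\log\ell$ is $2$-Lipschitz in the hyperbolic metric.

(3) $\int_0^1\varphi=L(z)$, and $1/L(z)\le\ell(z)\le2/\log(1+r^2/4)$.
\end{lem}

\begin{proof}
Let $G^\pm$ be the resolvents of $J_\theta$ restricted to $[1,\infty)$ and $(-\infty,0]$. Put $\m_+=G^+(1,1)$ and $\m_-=G^-(0,0)$. Then $f_1=b_0^2\m_+$ and $f_2=-1/\m_-$ are Herglotz functions. The resolvent identity and $\|G^+\delta_1\|^2=\im\m_+/r$, with its analogue for $G^-$, give
\begin{equation}\label{tau1}
\tau_1=\frac{|b_0|\sqrt{\im\m_+\im\m_-}}{|1-b_0^2\m_+\m_-|}=\frac{\sqrt{\im f_1\im f_2}}{|f_1+f_2|},\qquad e^{2\varphi}=1+\frac r{\im f_1}.
\end{equation}

(1) Put $d_j=f_j'/(4\ii\im f_j)$ and $\lambda_j=1-2\ii\im f_j/(f_1+f_2)$. Then $|\lambda_j|\le1$, and $|d_j|\le1/(4r)$ by the Schwarz--Pick lemma. Differentiation gives
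$$
\partial\log\tau_1=d_1\lambda_1+d_2\lambda_2,\qquad\partial\bar\partial\log\tau_1=-2(|d_1|^2+|d_2|^2).
$$
The gradient bound follows, and $\partial\bar\partial\tau_1/\tau_1=\partial\bar\partial\log\tau_1+|\partial\log\tau_1|^2\le0$.

(2) By \eqref{tau1}, $|\nabla\varphi|\le(1-e^{-2\varphi})/r\le2\varphi/r$. Now use $1-\log\tau_N=1-\log\tau_1+\sum_{k=1}^{N-1}\varphi(\theta+k\alpha)$.

(3) We have $u_+(1)=-b_0\m_+u_+(0)$. The ratio $\|u_+\|_{\ge1}/|u_+(1)|=\|G^+\delta_1\|/|\m_+|$ is continuous and positive in $\theta$. So $\varphi+\log|b\m_+|$ is a coboundary. Since $\int_0^1\log|b|=0$, we get $\int\varphi=-\int\log|\m_+|$, which equals $L$ by the Thouless formula. The lower bound on $\ell$ follows from \eqref{birk} and Birkhoff's theorem. The upper bound follows from $\im f_1\le4/r$.
\end{proof}

Given an integer $q\ge1$, let $\chi_j$ be the projection onto the block $(jq,(j+1)q]$.

\begin{lem}\label{strip}
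Suppose $\ell(z)\le C_0q$. With constants depending only on $C_0$:

(1) $G_\theta(z)$ is holomorphic in $|\im\theta|<c/q$, with $r\|G_\theta\|\le C$ there.

(2) For real $\theta$, $r\|\chi_iG_\theta\chi_j\|\le Ce^{-c|i-j|}$ and $r\|\chi_i\partial_\theta G_\theta\chi_j\|\le Cqe^{-c|i-j|}$. In particular $r\|\partial_\theta G_\theta\|\le Cq$ and $\tau_1(\theta,z)\le Cq|\theta|$.

(3) If $\re z\in\Sigma$, then $\tau_0(\cdot,z)\ge1/5$ on some real interval of length $c/q$.
\end{lem}

\begin{proof}
The matrix $G_\theta$ is symmetric and $\tau_N\le e^{1-N/\ell}$, which gives the first bound in (2). Hence $r\|e^{-\pi yX}G_\theta e^{\pi yX}\|\le C$ for $|y|\le c/q$, and Lemma \ref{dual} gives (1). By the three lines theorem the block decay persists in half of the strip. Cauchy's estimate then bounds the derivatives. The last bound in (2) holds because $\tau_1(0,z)=0$.

By the weighted Hardy inequality \cite{Mu}, the kernel $|u_-(j)u_+(k)|1_{j\le k}$ has norm at most $2\sup_k\|u_-\|_{\le k}\|u_+\|_{\ge k}$. If $\re z\in\Sigma$, this gives $1=r\|G_\theta\|\le4\sup\tau_0$. Now (3) follows from (2).
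\end{proof}

We shall use a standard consequence of the Riesz decomposition and Harnack's inequality.

\smallskip\noindent
(S) \emph{Let $v\le0$ be subharmonic in $|\im w|<c/q$, and let $w_0$ be real. Then the means of $|v|$ over $B(w_0,2/q)$ and over the rectangle $B(w_0,2/q)+\ii B(0,c/(2q))$ are at most $C(c)|v(w_0)|$.}

\smallskip\noindent
In the setting of Lemma \ref{strip}, it applies to $v=\log\tau_N(\cdot,z)-C$.

\section{A nested covering of the spectrum}\label{s4}

\begin{prop}\label{scale}
For a suitable absolute $C_1\ge3$, define $z_n(E)=E+\ii r_n(E)$, for $E\in\Sigma$, by $L(z_n(E))=C_1/q_n$. Then, with $q=q_n$:

(1) $\ell(z_n(E))\le Cq$.

(2) The mean of $\log\tau_{2q}(\cdot,z_n(E))$ over any real interval of length $2/q$ is at least $-C$.

(3) $y\,\partial_yL(E+\ii y)\ge c/q$ for all $y\ge r_n(E)$.
\end{prop}

\begin{proof}
By Lemma \ref{harn} there is $z=E+\ii r$ with $\ell(z)=2q$. We first work at this point.

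Choose $N$ and $\theta_0$ with $1-\log\tau_N(\theta_0)\le N/q$; then $N\ge q$. By (S), the integral of $-\log\tau_N$ over $B(\theta_0,2/q)$ is at most $CN/q^2$. Any $q$ consecutive translates of this interval by $\alpha$ cover $\T$. So by \eqref{birk} the integral is at least $\lfloor N/q\rfloor L(z)$. Hence $L(z)\le C_1/q$ for an absolute $C_1$, which we now fix.

Choose $\theta_1$ with $\tau_0(\theta_1)\ge1/5$, and put $\Delta_1=B(\theta_1,2/q)$. Its first $3q$ translates have bounded overlap. By (S) and \eqref{birk},
$$
-\int_{\Delta_1}\log\tau_{3q}\le C/q+CL(z)\le C/q .
$$
Any interval of length $2/q$ lies in an integer translate of $\Delta_1+k\alpha$ for some $0\le k<q$. By \eqref{rank}, $\tau_{2q}(\theta+k\alpha)\ge\tau_{3q}(\theta)$. This proves (2) at $z$.

Take $N\le Cq$ with $\tau_N\le1/10$ on $\R$. On the interval of Lemma \ref{strip}(3) we have $r\|G_\theta P_{[0,N)}\|\ge1/10$, so $\sum_{k=0}^{N-1}r^2\|G_{\theta+k\alpha}\delta_0\|^2\ge1/100$. Integrating and using bounded overlap gives $\int_0^1r^2\|G_\theta\delta_0\|^2d\theta\ge c/q$. The left side is the value at $y=r$ of
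\begin{equation}\label{dL}
y\,\partial_yL(E+\ii y)=\int\frac{y^2}{(x-E)^2+y^2}\,d\omega(x),
\end{equation}
which increases with $y$. Since $r\le r_n(E)$, this proves (3). It also gives $C_1\ge c\log(r_n(E)/r)$. So $z$ and $z_n(E)$ are at bounded hyperbolic distance, and Lemma \ref{harn}(2) transfers (1) and (2) to $z_n(E)$.
\end{proof}

We record some consequences, for $E\in\Sigma$ and $r=r_n(E)$. By \eqref{dL} and Harnack's inequality, $\frac12\omega(B(E,y))\le y\partial_yL\le L(E+\ii y)$. Therefore
\begin{equation}\label{omega}
\omega(B(E,y))\le\frac{Cy}{q_nr}\quad(y\ge r),\qquad
\omega(B(E,y))\le\frac{C}{q_n\log(r/y)}\quad(y<r).
\end{equation}
The second bound comes from integrating \eqref{dL}, as in \cite{CS}. By the first, the region $|x-E|>Kr$ contributes at most $C/(Kq_n)$ to \eqref{dL} at $y=r$. So we can fix an absolute $K\ge1$ with
\begin{equation}\label{mass}
\omega(B(E,Kr_n(E)))\ge c/q_n .
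\end{equation}
Integrating Proposition \ref{scale}(3) at level $n+1$ gives
\begin{equation}\label{ratio}
0\le\log\big(r_n(E)/r_{n+1}(E)\big)\le Cq_{n+1}/q_n .
\end{equation}
Finally, for $E,E'\in\Sigma$ and with constants depending on $C_0$,
\begin{equation}\label{comp}
|E-E'|\le C_0\max(r_n(E),r_n(E'))\quad\Longrightarrow\quad r_n(E)\asymp r_n(E').
\end{equation}
Indeed, if $r_n(E')\le r$, then $cq_n^{-1}\log(r/r_n(E'))\le L(E'+\ii r)\le C/q_n$ by Harnack's inequality.

\subsection{The covering}

Let $\D_n$ consist of the maximal half-open dyadic intervals $I$ such that $|I|\le r_n(E)$ for some $E\in I\cap\Sigma$. These are disjoint and cover $\Sigma$, and $\D_{n+1}$ refines $\D_n$. By maximality and \eqref{comp}, $|I|\asymp r_n(E)$ for every $E\in I\cap\Sigma$. Since $r_0\asymp1$, the family $\D_0$ is as required.

Let $I^*$ be the concentric dilate of $I\in\D_n$ by a large absolute factor. By \eqref{omega} and \eqref{mass}, $\omega(I^*)\asymp1/q_n$. By \eqref{comp}, two members of $\D_n$ whose dilates meet have comparable lengths. Hence the dilates have bounded overlap.

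\smallskip
\noindent{\bf Proof of Theorem \ref{cover}(1).}
The dilates of the members of $\D_m(I)$ lie in $I^*$. Comparing $\omega$-measures gives $\#\D_m(I)\le Cq_m/q_n$.

For the lengths, consider the positive superharmonic function
$$
h(\zeta)=q_m\int_{-1/q_m}^{1/q_m}\tau_1(\theta,\zeta)\,d\theta .
$$
Let $z=z_n(E)$ with $E\in I\cap\Sigma$. Lemma \ref{strip}(2) gives $h(z)\le Cq_n/q_m$. By Proposition \ref{scale}(2) and Jensen's inequality, $h(z_m(E'))\ge c$ for all $E'\in\Sigma$. By Lemma \ref{harn}(1), $h\ge c$ on every segment $I'+\ii|I'|$ with $I'\in\D_m$. Put
$$
g(\zeta,w)=\frac12\log\Big(1+\frac{4\im\zeta\,\im w}{|\zeta-w|^2}\Big),\qquad
\Gamma(\zeta)=\sum_{I'\in\D_m(I)}\frac1{|I'|}\int_{I'}g(\zeta,x+\ii|I'|)\,dx .
$$
For $\zeta=x_0+\ii y$ and all $v>0$, we have $g(\zeta,x+\ii v)/v\le Cy^{-1}\log(1+y^2/(x-x_0)^2)$. The $I'$ are disjoint, so $\Gamma\le C$. The Green potential $\Gamma$ is harmonic off the segments and vanishes on $\R$ and at infinity. By the maximum principle, $h\ge c\Gamma$. Since $\Gamma(z)\ge c\sum|I'|/|I|$, the result follows. \hfill$\Box$

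\smallskip
In particular,
\begin{equation}\label{shrink}
r_m(E)\le C\,r_n(E)\,q_n/q_m\qquad(m\ge n).
\end{equation}

\section{Large partial quotients}\label{s5}

Fix $I\in\D_n$ and $E\in I\cap\Sigma$. Write
$$
p/q=p_n/q_n,\quad\delta=q\alpha-p,\quad a=q_{n+1}/q,\quad z=E+\ii r=z_n(E),\quad G_\theta=G_\theta(z).
$$
Thus $1/(2a)<q|\delta|<1/a$. The unitary $(Ru)_j=(-1)^{pj}u_{j+q}$ satisfies $RJ_\theta=J_{\theta+\delta}R$. For $x\in I$ define
$$
\sigma(x)=\min\{\|(J_0-x)G_0\xi\|:\ \xi=\chi_0\xi,\ \|\xi\|=1\}.
$$
Since $(J_0-x)G_0=1-(x-z)G_0$, we have $\sigma\le C$. We show that long subintervals of $I$ occur only where $\sigma$ is small, and that this region carries few states.

\subsection{A barrier estimate}

\begin{lem}\label{barrier}
For $x\in I\cap\Sigma$, $r_{n+1}(x)\le Cr\,e^{-ca\sigma(x)}$.
\end{lem}

\begin{proof}
Write $\zeta=x+\ii y=z_{n+1}(x)$ and $\sigma=\sigma(x)$. By \eqref{shrink}, $y\le Cr/a$, so we may assume that $a\sigma$ is large. Then $|\zeta-z|\asymp r$ and $y/r\le\sigma/4$. Put
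$$
A_\theta=(J_\theta-\zeta)G_\theta=1-(\zeta-z)G_\theta,\qquad A_\theta^{-1}=1+(\zeta-z)G_\theta(\zeta).
$$
Thus $\|A_\theta^{-1}\|\le Cr/y$. Let $M=\lfloor c_0a\sigma\rfloor\ge1$ with $c_0$ small, and let $|\theta|\le1/q_{n+1}$.

For $0\le j\le2M+1$, the phase $\theta_j=-j\delta$ satisfies $q|\theta-\theta_j|\le4c_0\sigma$. At this phase the bond $jq$ vanishes. So the blocks of $A$ between $\chi_j$ and $\chi_i$ vanish at $\theta_j$ if $i<j$, and at $\theta_{j+1}$ if $i>j$. Conjugation by $R^j$ also gives $\|A_{\theta_j}\chi_jv\|\ge\frac34\sigma\|\chi_jv\|$ for all $v$. By Lemma \ref{strip}(2), for $0\le j\le2M$ and $i\ne j$,
$$
\|\chi_iA_\theta\chi_j\|=\|\chi_jA_\theta\chi_i\|\le Cc_0\sigma e^{-2\gamma|i-j|},\qquad\|\chi_jA_\theta\chi_jv\|\ge\tfrac12\sigma\|\chi_jv\|,
$$
where $2\gamma$ is the decay rate in that lemma.

Let $f=P_{\le0}f$ be a unit vector and $v=A_\theta^{-1}f$. For $0\le j\le2M$ we have $\chi_jA_\theta v=0$, hence
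$$
\|\chi_jv\|\le Cc_0\sum_{i\ne j}e^{-2\gamma|i-j|}\|\chi_iv\| .
$$
Put $v_j=e^{\gamma(M-|j-M|)}\|\chi_jv\|$. If $c_0$ is small, then $v_j\le\frac12\sup_iv_i$ for $0\le j\le2M$. For all other $j$, $v_j\le\|v\|$. So $v_j\le\|v\|$ for every $j$.

Let $P=P_{>Mq}$. Since $Pf=0$,
$$
\|A_\theta Pv\|=\|[A_\theta,P]v\|\le C\sum_je^{-2\gamma|j-M|}\|\chi_jv\|\le Ce^{-\gamma M}\|v\| .
$$
Thus $\|Pv\|\le C(r/y)^2e^{-\gamma M}$. As $Pv=(\zeta-z)PG_\theta(\zeta)f$, we obtain
$$
\tau_{Mq+1}(\theta,\zeta)\le C(r/y)e^{-\gamma M}\qquad(|\theta|\le1/q_{n+1}).
$$
For small $c_0$ we have $Mq+1\le2q_{n+1}$. By Proposition \ref{scale}(2) at level $n+1$, the left side is at least $c$ for some such $\theta$.
\end{proof}

\subsection{The initial value problem}

For an interval $W=[j_1,j_2]\subset\Z$, let $Q_W(\theta,\zeta)f$ be the restriction to $W$ of the solution of $(J_\theta-\zeta)u=f$ with $u_{j_1-1}=u_{j_1}=0$. This matrix is strictly triangular and involves only the bonds inside $W$. Write $w_j(u,v)=b_j(u_{j+1}v_j-u_jv_{j+1})$. If $u,v$ solve the homogeneous equation and have Wronskian $w\ne0$, the entries of $Q_W$ below the diagonal are $(u_jv_k-u_kv_j)/w$. So its Hilbert--Schmidt norm satisfies
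\begin{equation}\label{gram}
|w|^2\|Q_W\|_2^2=\|u\|_W^2\|v\|_W^2-|\langle u,v\rangle_W|^2 .
\end{equation}
Call the bond $k$ \emph{weak} if $q\|\theta+k\alpha\|_\T<1/4$. Distinct weak bonds are at least $q$ apart.

\begin{lem}\label{volt}
Let $\theta\in\Theta$, $\#W\le2q$ and $|\zeta-E|\le C_0r$. If $W$ has no weak bond, then $r\|Q_W(\theta,\zeta)\|_2\le C$. If its only weak bond is $k$, then $r\|Q_W(\theta,\zeta)\|_2\le C/(q\|\theta+k\alpha\|_\T)$. Here $C=C(C_0)$.
\end{lem}

\begin{proof}
We may take $W=[0,N]$. Let $D$ be the disc with centre $\theta$ and radius $c/q$, with $c$ small. Then $Q_W(\cdot,\zeta)$ has at most one pole $\vartheta_0$ in $4D$; it is simple and comes from the weak bond. Put $\Pi(\vartheta)=q(\vartheta-\vartheta_0)$, or $\Pi=1$ if there is no pole.

For nonreal $\vartheta\in4D$, \eqref{gram}, \eqref{rank} and Lemma \ref{strip} give
$$
r\|Q_W(\vartheta,z)\|_2\le r\|u_-\|_{\le N}\|u_+\|_{\ge0}=\frac{\tau_0(\vartheta)\tau_0(\vartheta+N\alpha)}{\tau_N(\vartheta)}\le\frac C{\tau_N(\vartheta)} .
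$$
By Proposition \ref{scale}(2), $\tau_N\ge c$ somewhere in $B(\theta,1/q)$. By (S), the mean of $|\log\tau_N|$ over $3D$ is bounded. The submean inequality for $\log\|r\Pi Q_W(\cdot,z)\|_2$ now gives $r\|\Pi Q_W(\cdot,z)\|_2\le C$ on $2D$.

Choose a circle about $\theta$ in $2D$ on which $|\Pi|\ge c$. We have
$$
Q_W(\vartheta,\zeta)=\big(1-(\zeta-z)Q_W(\vartheta,z)\big)^{-1}Q_W(\vartheta,z).
$$
For nilpotent $A$, Carleman's inequality states that $\|(1-A)^{-1}\|\le\exp\frac12(1+\|A\|_2^2)$. So $r\|Q_W(\cdot,\zeta)\|_2\le C$ on the circle. The maximum principle gives $r|\Pi(\theta)|\,\|Q_W(\theta,\zeta)\|_2\le C$.
\end{proof}

Let $J_W$ be the restriction of $J_\theta$ to $W$. Both $(J_W-z)^{-1}$ and $P_WG_\theta P_W$ have norm at most $1/r$, and differ from $Q_W(\theta,z)$ by rank at most two. So if $\#W\le 2q$ and $W$ has no weak bond,
\begin{equation}\label{HS}
r\|(J_W-z)^{-1}\|_2+r\|P_WG_\theta P_W\|_2\le C .
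\end{equation}
By continuity, this includes the case $\theta=0$, $W=[1,q]$.

\subsection{Counting states}

\begin{lem}\label{dos}
There is an absolute $\epsilon_0>0$ such that, if $1/a\le\epsilon\le\epsilon_0$, $x\in I$ and $\sigma(x)\le\epsilon$, then $\omega(B(x,\epsilon r))\le C\epsilon\log(1/\epsilon)/q$.
\end{lem}

\begin{proof}
Fix $\theta\in\Theta$. A \emph{window} is an interval of $2q$ sites. For sequences, $O(\cdot)$ refers to the $\ell^2$ norm on every window.

\emph{Step 1: approximate solutions.} We use a Fourier transform related to the polynomial solutions of Wiegmann and Zabrodin \cite{WZ}. Put
$$
\F_\theta(j,k)=(2q)^{-1/2}\,\ii^{j+k}\exp\big(\ii\pi(k-\tfrac12)(\theta+(j-\tfrac12)\alpha)\big).
$$
The expression $b(s+\frac\alpha2)e^{\ii\pi t}-b(s-\frac\alpha2)e^{-\ii\pi t}$ is symmetric in $s$ and $t$. Taking $s=\theta+(j-\frac12)\alpha$ and $t=(k-\frac12)\alpha$ shows that $J_\theta\F_\theta=\F_\theta J_0$.

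Restrict $j$ to a window and $k$ to a block. Up to unimodular row and column factors, we obtain the matrix
$$
(2q)^{-1/2}e^{\ii\pi jkp/q}e^{\ii\pi jk\delta/q},\qquad0\le j<2q,\quad0\le k<q .
$$
Without its last factor this is an isometry. Expanding that factor in a power series shows that the matrix is within $C/a$ of this isometry.

Let $\xi$ attain $\sigma(x)$. Put $\eta=(J_0-x)G_0\xi$ and $\xi'=\xi-\eta=(x-z)G_0\xi$, so that $(J_0-x)\xi'=(x-z)\eta$. For $i\ne0$, the block $\chi_iG_\vartheta\chi_0$ vanishes at $\vartheta=0$ or at $\vartheta=-\delta$. So $\|\chi_i\eta\|\le Ca^{-1}e^{-c|i|}$ by Lemma \ref{strip}, and $\sum_{i\in\Z}\|\chi_i\eta\|\le C\epsilon$. Define
$$
F=\F_\theta\xi',\qquad\tilde F=R\F_{\theta-\delta}\xi' .
$$
Then $(J_\theta-x)F$ and $(J_\theta-x)\tilde F$ are $O(\epsilon r)$. Also $F=\F_\theta\xi+O(\epsilon)$, so $F$ has norm $1+O(\epsilon)$ on each window. Since $k|\delta|\le1/a$ on the support of $\xi$, the formula for $\F$ gives
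$$
\tilde F=RF+O(\epsilon),\qquad R^2F=(-1)^{pq+p+q}F+O(\epsilon)=-F+O(\epsilon).
$$

Given a window $W$, choose $\lambda\in\{1,\ii\}$ such that $\Phi_1=\re(\lambda F)$ has $\|\Phi_1\|_W\ge1/2$. Put $\Phi_2=\re(\lambda\tilde F)$. If $W'$ is the left half of $W$, then $\langle u,v\rangle_W=\langle u,v\rangle_{W'}+\langle Ru,Rv\rangle_{W'}$. Therefore
\begin{equation}\label{orth}
\langle\Phi_1,\Phi_2\rangle_W=O(\epsilon),\qquad\|\Phi_2\|_W=\|\Phi_1\|_W+O(\epsilon).
\end{equation}

\emph{Step 2: long intervals have few eigenvalues.} Put $\rho_k=\|q\theta+k\delta\|_\T\le q\|\theta+k\alpha\|_\T$. Let $M\ge1$, and let $\Lambda$ be an interval of at most $Mq$ sites on which $\rho_k\ge\rho\ge C_2\epsilon M$, with $C_2$ large. We claim that $J_\Lambda$ has at most two eigenvalues in $B(x,\epsilon r)$.

Otherwise some real unit combination $\psi$ of three eigenvectors vanishes at both ends of $\Lambda$. Extended by zero, it satisfies $\|(J_\theta-x)\psi\|\le\epsilon r$. Green's identity gives $|w_j(\psi,\Phi_i)|\le C\epsilon r\sqrt M$ for all $j$.

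A window whose middle bond is weak has no other weak bond. So $\Lambda$ is covered, with overlap at most two, by $O(M)$ windows with at most one weak bond each. On these windows $\rho_k\ge\rho/2$, so $\|Q_W(\theta,x)\|_2\le C/(r\rho)$ by Lemma \ref{volt}.

Fix one such $W=[j_1,j_2]$. For a sequence $u$, let $u^0$ be the solution of $J_\theta u^0=xu^0$ which equals $u$ at $j_1-1$ and $j_1$. Then $u-u^0=Q_W(J_\theta-x)u$ on $W$. In particular $\|\Phi_i-\Phi_i^0\|_W\le C\epsilon/\rho$, which is small. By \eqref{orth} and \eqref{gram}, $|w(\Phi_1^0,\Phi_2^0)|\ge cr\rho$. Expand $\psi^0$ in the basis $\Phi^0_1,\Phi_2^0$, using $w(\psi^0,\Phi_i^0)=w_{j_1-1}(\psi,\Phi_i)$. This gives
$$
\|\psi\|_W\le\frac C{r\rho}\big(\epsilon r\sqrt M+\|(J_\theta-x)\psi\|_W\big).
$$
Summing the squares over the windows yields $1\le C\epsilon M/\rho$. This is false for large $C_2$.

\emph{Step 3: counting.} Removing a bond changes the number of eigenvalues in an interval by at most two. Consider one period of $k\mapsto\rho_k$, of length $1/|\delta|\asymp aq$. For each dyadic $\rho\ge C_2\epsilon$, the set $\{\rho\le\rho_k<2\rho\}$ splits into $O(\epsilon a)$ intervals as in Step 2. What remains lies in $\{\rho_k\le2C_2\epsilon\}$. It splits into $O(\epsilon a)$ intervals of at most $q$ sites without weak bonds. By \eqref{HS}, each of these has $O(1)$ eigenvalues in $B(x,\epsilon r)$. So there are $O(\epsilon a\log(1/\epsilon))$ eigenvalues per period. Dividing by $aq$ proves the lemma.
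\end{proof}

\noindent{\bf Proof of Theorem \ref{cover}(2).}
By Lemma \ref{barrier}, each interval to be counted contains a point with $\sigma(x)\le\epsilon:=Ct/a$. We may assume that $\epsilon$ is small, since otherwise part (1) suffices.

We claim that $\{x\in I:\sigma(x)\le\epsilon\}$ is covered by $O(1)$ intervals $B(x_j,C\epsilon r)$ with $\sigma(x_j)\le\epsilon$. Suppose that this set contains $k$ points which are $k\epsilon r$-separated, with minimizers $\xi_1,\dots,\xi_k$. Then $\|(G_0-(x_j-z)^{-1})\xi_j\|\le\epsilon/r$. Since $G_0$ is normal, $|\langle\xi_i,\xi_j\rangle|\le C/k$ for $i\ne j$, so the Gram matrix has norm at most $C$. Also $r\|\chi_0G_0\xi_j\|\ge c$. By \eqref{HS}, $k\le Cr^2\|\chi_0G_0\chi_0\|_2^2\le C$. For a fixed $k$ above this bound, a maximal $k\epsilon r$-separated subset has fewer than $k$ points. This proves the claim.

The dilates of the intervals to be counted have length at most $Cr/a$. After enlarging $C$, they lie in $\bigcup_jB(x_j,C\epsilon r)$. By Lemma \ref{dos}, their number is at most $Cq_{n+1}\epsilon\log(1/\epsilon)/q\le Ct\log(2a)$. \hfill$\Box$

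\section{Bounded partial quotients}\label{s6}

\begin{prop}\label{gain}
For every $A$ there is $M$ such that $Z_{1/2}(n,n+M)\le1/4$ whenever $q_{k+1}\le Aq_k$ for $n\le k<n+M$.
\end{prop}

\begin{proof}
Put $m=n+M$. In this proof constants may depend on $A$, but not on $M$ or on the integer $j$ below. By \eqref{ratio}, $r_{k+1}\asymp r_k$ for $n\le k<m$.

\emph{Step 1: porosity.} There is $j_0$ with the following property. If $E\in\Sigma$ and $r_{m-j_0}(E)\le\rho\le r_n(E)$, then every subinterval of $B(E,\rho)$ of length $\rho/2$ contains an interval of length $c\rho$ disjoint from $\Sigma$.

Indeed, choose $n\le k\le m-j_0$ with $r_k(E)\asymp\rho$. Then $B(E,\rho)$ meets $O(1)$ members of $\D_k$, each of length $O(\rho)$. By Theorem \ref{cover}(1), their descendants in $\D_{k+j_0}$ number at most $CA^{j_0}$, and have total length at most $\rho/4$ if $j_0$ is large.

\emph{Step 2: gap edges.} Fix $c_1>0$, on which the constants in this step may depend. Let $j$ be large, $n\le k\le m-j$, and $I\in\D_k$ with $\omega(I)\ge c_1/q_k$. We find $I'\in\D_{k+j}(I)$ with
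\begin{equation}\label{edge}
\omega(I')\ge c/q_{k+j},\qquad q_{k+j}|I'|^{1/2}\le Cj^{-1}q_k|I|^{1/2}.
\end{equation}

By the second bound in \eqref{omega}, $I\cap\Sigma$ has a point at distance at least $c|I|$ from $\partial I$. Apply Step 1 just to the left of this point. We obtain $E\in I\cap\Sigma$, at distance at least $c|I|$ from $\partial I$, and $\gamma$ with $c|I|\le\gamma\le r_k(E)$, such that $(E-\gamma,E)$ is disjoint from $\Sigma$. Translate so that $E=0$. By Harnack's inequality, $L(\ii\gamma)\ge c/q_k$.

The map $w=\sqrt{z/(z+\gamma)}$ sends $\mathbb C\setminus((-\infty,-\gamma]\cup[0,\infty))$ into the upper half-plane, and $L$ is positive and harmonic in this domain. The image is the whole upper half-plane. Harnack's inequality and the Poisson formula in $w$ give, for $0<y\le\gamma$,
$$
L(\ii y)\ge\frac c{q_k}\sqrt{\frac y\gamma},\qquad L(\ii y)\ge c\sqrt y\int_y^\gamma L(x)x^{-3/2}\,dx .
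$$
Take $y=r_{k+j}(E)$. For $Cy\le\rho\le\gamma$, Step 1 and Harnack's inequality give $L(x)\ge cL(\ii\rho)\ge cq_k^{-1}\sqrt{\rho/\gamma}$ on a subinterval of $[\rho/2,\rho]$ of length $c\rho$. By \eqref{shrink} there are at least $cj$ such dyadic $\rho$. Hence
$$
C_1/q_{k+j}=L(\ii y)\ge cj\,q_k^{-1}\sqrt{y/|I|}.
$$
The interval $B(E,Ky)$ meets $O(1)$ members of $\D_{k+j}$. They have length comparable to $y$, so they lie in $I$. By \eqref{mass}, one of them satisfies \eqref{edge}.

\emph{Step 3: a martingale.} Suppose that $I_0\in\D_n$ has $\sum_{I'\in\D_m(I_0)}|I'|^{1/2}>\frac14|I_0|^{1/2}$. Define
$$
f=\sum_{I'\in\D_m(I_0)}\frac{|I'|^{1/2}}{\omega(I'^*)}\,1_{I'^*},
$$
which is supported in $I_0^*$. Let $I\in\D_k$ with $n\le k\le m$. The $I'$ whose dilates meet $I$ lie in $O(1)$ members of $\D_k$, of length comparable to $|I|$. So Theorem \ref{cover}(1) and bounded overlap give
\begin{equation}\label{f}
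\int_If\,d\omega\le C|I|^{1/2},\qquad\int_If^2d\omega\le Cq_k|I|,\qquad\int f^2d\omega\le Cq_n|I_0| .
\end{equation}
Let $f_k$ be the conditional expectation of $f$, with respect to $\omega$, on the partition $\D_k$.

At most $Cq_k/q_n$ members of $\D_k$ meet $I_0^*$, and they satisfy $\sum|I|^{1/2}\le C|I_0|^{1/2}$. Call $I\in\D_k$ \emph{heavy} if $\int_If\,d\omega\ge c_2|I|^{1/2}$. For small $c_2$, the heavy intervals carry half of $\int f\,d\omega$. By \eqref{f} and Cauchy--Schwarz,
$$
\sum_{\rm heavy}|I|^{1/2}\ge c|I_0|^{1/2},\qquad\sum_{\rm heavy}q_k|I|\ge cq_n|I_0| .
$$

Let $I$ be heavy. Then $f_k\ge cq_k|I|^{1/2}$ on $I$, and $\omega(I)\ge(\int_If)^2/\int_If^2\ge c_1/q_k$ for a fixed $c_1$. Take $I'$ from Step 2. By \eqref{f} and \eqref{edge}, $f_{k+j}\le Cq_{k+j}|I'|^{1/2}\le f_k/2$ on $I'$, once $j$ is fixed large enough. Therefore
$$
\int|f_{k+j}-f_k|^2d\omega\ge c\sum_{\rm heavy}\frac{q_k^2|I|}{q_{k+j}}\ge cA^{-j}q_n|I_0|\qquad(n\le k\le m-j).
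$$
Martingale increments are orthogonal, so \eqref{f} gives $\lfloor M/j\rfloor\le CA^j$. This fails for large $M$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{cover}(3).}
By \eqref{Z} there is an absolute $A$ such that $Z_{1/2}(n,m)\le1/4$ whenever $q_{k+1}>Aq_k$ for some $n\le k<m$. Let $M_0$ be given by Proposition \ref{gain} for this $A$. \hfill$\Box$

\section{Proof of Theorem \ref{main-3}}\label{s7}

\subsection{A dense set of frequencies}

For part (1) it suffices to treat $d=2$. For rational $\alpha$, $\Sigma_\alpha$ is a finite union of nondegenerate intervals. Start with any rational pair and a nondegenerate compact interval
$$
\Delta\subset\operatorname{int}\Sigma_{\alpha_1}+\operatorname{int}\Sigma_{\alpha_2}.
$$
By compactness there is $\gamma>0$ such that each point of $\Delta$ equals $x+x'$ with $x\in\Sigma_{\alpha_1}$ and $B(x',\gamma)\subset\Sigma_{\alpha_2}$. By continuity of the spectrum, the inclusion persists when $\alpha_1$ is replaced by any sufficiently close rational. The same holds for $\alpha_2$.

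Enumerate the lines with rational coefficients, and change the two coordinates in turn. In round $k$, move off the $k$-th line. Keep all later changes so small that the limit stays off that line and near the starting pair. The limit is rationally independent, and by continuity its spectrum contains $\Delta$. \hfill$\Box$

\subsection{Descending the covering at different speeds}

\begin{lem}\label{choice}
There is an absolute $j_0$ such that, for $E\in\Sigma$ and $r=r_n(E)$, the set $\Sigma\cap B(E,Kr)$ contains:

(1) two points at distance at least $cr$;

(2) a point $E'$ with $r_{n+1}(E')\le Cr\exp(-ca_{n+1}/\log(2a_{n+1}))$;

(3) if $a_{n+1}=\dots=a_{n+j_0}=1$ and $m>n$, a point $E'$ with $r_m(E')\ge cr(q_n/q_m)^2$.
\end{lem}

\begin{proof}
Part (1) follows from \eqref{omega} and \eqref{mass}. By \eqref{mass}, $\Sigma\cap B(E,Kr)$ meets at least $ca_{n+1}$ members of $\D_{n+1}$, which lie in $O(1)$ members of $\D_n$. So (2) follows from Theorem \ref{cover}(2).

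For (3), let $\mu$ be the spectral measure of $J_0$ at $\delta_1$; this measure is also used in \cite{QW}. At $\theta=0$, reflection gives $\m_-=\m_+=:\m$. By \eqref{tau1}, $\im\m=\lim_{\theta\to0}\tau_1/|b(\theta)|$. So $\im\m(z_k(E'))\le Cq_k$ for all $k$ and $E'\in\Sigma$, by Lemma \ref{strip}(2). Hence
\begin{equation}\label{mu}
\mu(I)\le Cq_k|I|\qquad(I\in\D_k).
\end{equation}

We prove the reverse bound at $z=z_n(E)$. Put $q=q_n$ and $N=q_{n+j_0}\le2^{j_0}q$. For large $j_0$, the interior of the interval in Lemma \ref{strip}(3) contains, modulo one, points $k\alpha$ and $-k'\alpha$ with $1\le k\le N$ and $0\le k'<N$. Let $\theta\in\Theta$ tend to zero. Since $\tau_1(\theta)\to0$, \eqref{rank} gives
$$
r\|u_-\|_{[1,k]}\|u_+\|_{\ge1}\ge\tfrac1{10},\qquad r\|u_-\|_{\le0}\|u_+\|_{[-k',0]}\ge\tfrac1{10}.
$$
Let $W=[1-N,N]$. For $i>j$ we have $u_-(i)u_+(j)=G_\theta(i,j)-Q_W(i,j)$. Apply Lemma \ref{volt} at level $n+j_0$, where $r_{n+j_0}(E)\asymp r$ and only the bond $0$ is weak. We get
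$$
r\|u_-\|_{[1,k]}\|u_+\|_{[-k',0]}\le C/(q|\theta|).
$$
Dividing the product of the two lower bounds by this gives $\tau_1(\theta)\ge cq|\theta|$. Thus $\im\m(z)\ge cq$.

By \eqref{mu} and \eqref{comp}, $\mu(B(E,y))\le Cqy$ for $y\ge r$. So the region $|x-E|>Kr$ contributes at most $Cq/K$ to $\im\m(z)$. After enlarging $K$, we have $\mu(B(E,Kr))\ge cqr$. This interval meets at most $Cq_m/q$ members of $\D_m$. One of them has $\mu(I'\cap B(E,Kr))\ge cq^2r/q_m$, and \eqref{mu} gives $|I'|\ge cr(q/q_m)^2$.
\end{proof}

A \emph{state} is a pair $(E,n)$ with $E\in\Sigma$, and its \emph{time} is $-\log r_n(E)$. Fix a large absolute $j\ge j_0$. A \emph{move} replaces $(E,n)$ by a state $(E',m)$ with $|E'-E|\le Kr_n(E)$ and $m\ge n+j$. By \eqref{comp} and \eqref{shrink}, its duration is at least $\log(q_m/q_n)-C$, which is large. So any sequence of moves from time $T$ changes the energy by at most $2Ke^{-T}$. Lemma \ref{choice} and \eqref{ratio} provide three kinds of moves.

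\begin{itemize}
\item A \emph{branching} goes to level $n+j$ at either of the two points in (1). For large $j$, the two energies stay $cr_n(E)$ apart whatever moves follow.
\item A \emph{fast move} goes from a level $n$ followed by $j$ ones to any level $m\ge n+j$, in time at most $2\log(q_m/q_n)+C$.
\item A \emph{brake} is available at a level $n$ followed by the word $1^ja1^{2j}$ with $2\le a\le A$. It applies (2) at level $n+j$ and ends at level $n+j+1$. Its duration is at most $CA$, and at least its \emph{capacity} $(ca/\log(2a)-C)_+$.
\end{itemize}

\subsection{Random frequencies}

We use the General Theorem of Basu and Sly \cite{BS}, with alphabet $\{0,1\}$, good letter $0$, and all pairs except $(1,1)$ allowed. It gives the following.

\begin{thm}[\cite{BS}]\label{BS}
There are $R_0$ and $0<p<1/100$ such that, with positive probability, two independent Bernoulli$(p)$ sequences can be cut into nonempty words $x_1x_2\cdots$ and $y_1y_2\cdots$, of length at most $R_0$, with this property. For each $i$, either $x_i$ and $y_i$ both consist of zeros, or they are the single letters $0$ and $1$ in some order.
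\end{thm}

Call the level $n$ \emph{marked} if $a_{n+1}=\dots=a_{n+2j}=1$. Let $N\ge A$ be large and put $U=C_3R_0N$, with $C_3$ a large absolute constant. Starting at a marked level $n$, define a \emph{segment} $[n,m]$ as follows.

Let $m$ be the first marked level with $m\ge n+N$. Suppose that $\log(q_m/q_n)\le2N$, and that the brakes whose words lie in $a_{n+2j+1}\cdots a_m$ have total capacity at least $20U$. Then the segment is \emph{good} and has weight $0$. Otherwise redefine $m$ as the first marked level with $\log(q_m/q_n)\ge4U$. The segment is then \emph{bad} and has weight $k=\lfloor\log(q_m/q_n)/(4U)\rfloor$. The next segment starts at $m$.

A bad segment is crossed by one fast move, in a time between $3kU$ and $17kU$. A good segment can be crossed, for any \emph{target} $t\in[0,20U]$, in a time between $t$ and $t+U/R_0$. To do so, branch first, use the successive brakes until their total duration reaches $t$, and connect them by fast moves. The excess over $t$ is at most $4N+C(m-n)+CA\le C_3N$.

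\begin{lem}\label{random}
Let $\alpha$ be uniformly distributed. For suitable absolute $A$ and $N$, the following hold conditionally on any initial digits ending in $2j$ ones.

(1) The next segment has weight at least $k$ with probability at most $(p/2)^k$.

(2) Code successive good segments by $0$, and bad ones of weight $k$ by $1^k$. Using additional randomness, some zeros can be changed to ones so that the result is a Bernoulli$(p)$ sequence.
\end{lem}

\begin{proof}
A segment ending at $m$ is determined by the digits up to $a_{m+2j}$. The conditional law of the subsequent digits has bounded density with respect to the Gauss measure.

(1) The word $1^ja1^{2j}$ has Gauss measure at least $c/a^2$, and $\sum1/(a\log(2a))=\infty$. Choose $A$ so that the mean capacity per level exceeds $20C_3R_0$. L\'evy's constant $\pi^2/(12\log2)$ is less than $2$. By the ergodic theorem, the probability of a bad segment tends to zero as $N\to\infty$.

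Let $m_0\le n+CU$ be the first level with $\log(q_{m_0}/q_n)\ge4U$. For a bad segment,
$$
\log(q_m/q_n)-4U\le\sum_{i=m_0}^m\log(2a_i).
$$
Given the past, a digit exceeds $x$ with probability at most $C/x$, and the wait for a marked level has an exponential tail. So the sum exceeds $t$ with probability at most $CUe^{-ct}$. For $k\ge2$ take $t=4(k-1)U$. This proves (1) for large $N$.

(2) Let $X_0X_1\cdots$ be the code. We construct a randomized stopping position $S$ with $X_S=0$ and $\mathbb P(S=i)=(1-p)p^i$. Suppose that the events $\{S=l\}$ are defined for $l<i$. Summing over the starting position $l$ of the segment containing $i$, we get
$$
\mathbb P(S\ge i,\ X_i=1)\le\sum_{l\le i}p^l(p/2)^{i-l+1}\le p^{i+1}.
$$
So $\mathbb P(S\ge i,\ X_i=0)\ge(1-p)p^i$, and an independent coin selects $\{S=i\}$ inside this event. Replace $X_0\cdots X_S$ by $1^S0$, and repeat conditionally on the past.
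\end{proof}

\noindent{\bf Proof of Theorem \ref{main-3}(2).}
We show that there is $c_*>0$ such that, for almost every $(\alpha,\alpha')$, the sum $\Sigma_\alpha+\Sigma_{\alpha'}$ contains a compact set $\mathcal S$ of positive diameter with the property
\begin{equation}\label{perf}
\forall x\in\mathcal S\ \ \forall\rho\in(0,\operatorname{diam}\mathcal S]\ \ \exists x'\in\mathcal S:\quad c_*\rho\le|x-x'|\le\rho .
\end{equation}
This event is an $F_\sigma$, by compactness in the Hausdorff metric. By the martingale convergence theorem, it suffices to bound its probability from below, uniformly over products of continued fraction cylinders. At the cost of a constant factor, we may assume that both cylinders end in $2j$ ones. Choose a state for each frequency at the corresponding marked level.

\emph{Synchronization.} By \eqref{ratio}, the difference of the two times is at most a number $D$ depending only on the cylinders. Cross the segments in pairs. If both are good, suitable targets replace the bound $D$ by $\max(D-U,U)$. Otherwise it increases by at most $17U$ times the sum of the weights. This recursion depends only on the digits, and it has negative drift above $U$ by Lemma \ref{random}(1). So it reaches $U$ at an almost surely finite stopping time.

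From that time on, apply Lemma \ref{random}(2) independently to the two frequencies. With probability equal to a positive absolute constant, the modified codes can be cut as in Theorem \ref{BS}. Assume that this happens.

\emph{Construction.} Give each frequency a clock, equal to its time between segments. The move across a bad segment of weight $k$ is made at its first letter, but the clock advances in $k$ equal instalments, one per letter. A clock never exceeds the true time. So once it shows $T$, the energy changes by at most $2Ke^{-T}$.

In step $i$ we process the words $x_i$ and $y_i$. The \emph{leader} is the frequency whose word is $1$, or the first frequency if both words consist of zeros. It moves first, using the target $3U$ in its first segment if that is good, and target $0$ in any further segments. Its clock advances by an amount in $[3U,17U]$.

The other frequency, the \emph{follower}, has at most $R_0$ good segments to cross. In the first it takes as target the current difference of the clocks, which lies in $[2U,18U]$. In the others it takes target $0$. After the step, the clocks again differ by at most $U$.

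Keep both options at the follower's first branching in each step, and fix all other choices. The limits of the sum of the two energies form a compact set $\mathcal S\subset\Sigma_\alpha+\Sigma_{\alpha'}$.

Suppose that the follower branches at time $T$. The leader's clock then shows at least $T+2U$. So any two limits issuing from the two options differ by at least $ce^{-T}-4Ke^{-T-2U}\ge ce^{-T}/2$, provided $N$ is large. They differ by at most $Ce^{-T}$. Consecutive branching times differ by at most $20U$ and tend to infinity. Also $\operatorname{diam}\mathcal S\le Ce^{U-T_1}$, where $T_1$ is the first of them. This proves \eqref{perf} with an absolute $c_*$.

\emph{Conclusion.} By Theorem \ref{main}, $\mathcal S$ is almost surely a Cantor set. Apply \eqref{perf} at an endpoint of a gap, with $\rho$ equal to half its length. This shows that $\mathcal S$ has Newhouse thickness at least $c_*/2$. By Astels' theorem \cite{As}, a sum of Cantor sets with thicknesses $t_i$ contains an interval if $\sum t_i/(1+t_i)\ge1$. Grouping the frequencies in pairs, we may take $d_0=2\lceil1+2/c_*\rceil$. \hfill$\Box$

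\begin{thebibliography}{HLQZ}
\bibitem[As]{As} S. Astels, Cantor sets and numbers with restricted partial quotients, Trans. Amer. Math. Soc. 352 (2000).
\bibitem[ALSZ]{ALSZ} A. Avila, Y. Last, M. Shamis, Q. Zhou, On the abominable properties of the almost Mathieu operator with well-approximated frequencies, Duke Math. J. 173 (2024).
\bibitem[AMS]{AMS} J. Avron, P. van Mouche, B. Simon, On the measure of the spectrum for the almost Mathieu operator, Comm. Math. Phys. 132 (1990).
\bibitem[BS]{BS} R. Basu, A. Sly, Lipschitz embeddings of random sequences, Probab. Theory Related Fields 159 (2014); arXiv:1204.2931.
\bibitem[BJK1]{BJK1} S. Becker, S. Jitomirskaya, I. Krasovsky, Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum, arXiv:1909.04429.
\bibitem[BJK2]{BJK2} S. Becker, S. Jitomirskaya, I. Krasovsky, Hidden singularity and fractal dimensions for extended Harper operators, arXiv:2610.35822.
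\bibitem[Bo]{Bo} J. Bourgain, On the spectrum of lattice Schr\"odinger operators with deterministic potential I, II, J. Anal. Math. 87, 88 (2002).
\bibitem[BJ]{BJ} J. Bourgain, S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, J. Stat. Phys. 108 (2002).
\bibitem[CS]{CS} W. Craig, B. Simon, Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices, Comm. Math. Phys. 90 (1983).
\bibitem[DFG]{DFG} D. Damanik, J. Fillman, A. Gorodetski, Multidimensional almost-periodic Schr\"odinger operators with Cantor spectrum, Ann. Henri Poincar\'e 20 (2019).
\bibitem[Fa]{Fa} K. Falconer, Fractal Geometry, Wiley.
\bibitem[Go]{Go} I. J. Good, The fractional dimensional theory of continued fractions, Proc. Cambridge Philos. Soc. 37 (1941).
\bibitem[HLQZ]{HLQZ} B. Helffer, Q. Liu, Y. Qu, Q. Zhou, Cantor spectrum for multidimensional quasi-periodic Schr\"odinger operators, arXiv:2506.03577.
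\bibitem[HS]{HS} B. Helffer, J. Sj\"ostrand, Semi-classical analysis for Harper's equation III, M\'em. Soc. Math. France 39 (1989).
\bibitem[JZ]{JZ} S. Jitomirskaya, S. Zhang, Quantitative continuity of singular continuous spectral measures and arithmetic criteria for quasiperiodic Schr\"odinger operators, J. Eur. Math. Soc. 24 (2022).
\bibitem[KPS]{KPS} I. Kachkovskiy, L. Parnovski, R. Shterenberg, Smooth perturbation theory and generic Cantor spectrum for multi-dimensional monotone quasiperiodic operators, arXiv:2610.00733.
\bibitem[LS]{LS} Y. Last, M. Shamis, Zero Hausdorff dimension spectrum for the almost Mathieu operator, Comm. Math. Phys. 348 (2016).
\bibitem[Mu]{Mu} B. Muckenhoupt, Hardy's inequality with weights, Studia Math. 44 (1972).
\bibitem[QW]{QW} Y. Qu, P. Wang, Almost sure lower bound for the Hausdorff dimension of the spectrum of critical AMO, arXiv:2611.33930.
\bibitem[Ta]{Ta} A. Takase, On the spectra of separable 2D almost Mathieu operators, arXiv:2012.11827.
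\bibitem[To]{To} X. Tolsa, The dimension of harmonic measure on some AD-regular flat sets of fractional dimension, arXiv:2301.04084.
\bibitem[WZ]{WZ} P. Wiegmann, A. Zabrodin, Bethe-ansatz for the Bloch electron in magnetic field, Phys. Rev. Lett. 72 (1994).
\bibitem[WA]{WA} M. Wilkinson, E. Austin, Spectral dimension and dynamics for Harper's equation, Phys. Rev. B 50 (1994).
\end{thebibliography}

\end{document}
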